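# A type I dichotomy for C\*-diagonals with totally disconnected spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a separable C\*-algebra with a C\*-diagonal whose spectrum is totally disconnected. We prove that such a diagonal is unique up to conjugacy if $A$ is type I. Otherwise there are continuum many, and they cannot be classified by countable structures. Every unital simple infinite-dimensional AF algebra, in particular the CAR algebra, has continuum many non-conjugate Cantor spectrum diagonals of each diagonal dimension $d\in\{1,2,\dots,\infty\}$. These are classifiable by countable structures exactly when $d=1$.

## 1. Introduction

A *diagonal* in a C\*-algebra $A$ is a maximal abelian subalgebra $D$ with four properties: it contains an approximate unit of $A$, its normalisers generate $A$, it is the range of a faithful conditional expectation, and its pure states extend uniquely to states of $A$ [Ku]. We call $D$ *ample* if its spectrum is totally disconnected. Two diagonals are *conjugate* if an automorphism of $A$ carries one onto the other. We write $\dim_{\rm diag}$ for the diagonal dimension of Li, Liao and Winter [LLW].

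### Previous results

Every AF algebra has a standard diagonal, called an AF diagonal [SV]. It is unique up to conjugacy [Po, Theorem 5.7]. Blackadar [Bl] found other diagonals in the CAR algebra $M_{2^\infty}$, with one-dimensional spectrum. Li [Li] found continuum many Menger manifold diagonals in a large class of classifiable algebras.

For Cantor spectrum, Kopsacheilis and Winter [KW] proved that $M_{2^\infty}$ has a diagonal of each diagonal dimension $0,1,\dots,\infty$. This gives countably many conjugacy classes, and to our knowledge it is the best previous result for a UHF algebra. Cantor diagonals in Cuntz algebras were constructed in [SW, ES1], and Evington and Sibbel [ES2] obtained a countably infinite non-conjugate family in $\mathcal O_2$. Uncountable families are known in crossed products of Cantor minimal $\mathbb Z$-systems (see the introduction of [KW]), but those algebras are never AF.

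### New results

Sets of subalgebras of a separable C\*-algebra $A$ carry the Effros Borel structure, generated by the functions $D\mapsto\operatorname{dist}(a,D)$. Conjugacy on such a set is *smooth* if it has a Borel real-valued complete invariant. It is *classifiable by countable structures* if countable structures can be assigned in a Borel way so that conjugacy corresponds exactly to isomorphism.

**Theorem A.** *Let $A$ be a separable C\*-algebra with an ample diagonal $D$, and let $X$ be the spectrum of $D$.*

1. *If $A$ is type I, then $A$ is AF and all its ample diagonals are conjugate.*
2. *Suppose $A$ is not type I, and let $\max\{1,\dim_{\rm diag}(D\subset A)\}\le d\le\infty$. Consider the diagonals of $A$ with spectrum homeomorphic to $X$ and diagonal dimension exactly $d$.*
   - *(a) They form continuum many conjugacy classes, and conjugacy on them is not smooth.*
   - *(b) If $d\ge2$, conjugacy on them is not classifiable by countable structures. This holds already for a family whose Weyl groupoids are all isomorphic.*

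We assume neither simplicity, nuclearity, $\mathcal Z$-stability nor a unit. The bound $d\ge 2$ is sharp:

**Theorem B.** *An ample diagonal of diagonal dimension at most one in a separable C\*-algebra has trivial Weyl twist. Conjugacy of such diagonals is classifiable by countable structures.*

Applying these theorems to an AF diagonal gives the following strengthening of [KW, Theorems A and B].

**Corollary C.** *A separable AF algebra has a non-AF ample diagonal if and only if it is not type I. In every unital simple infinite-dimensional AF algebra, the Cantor spectrum diagonals behave as follows.*

| Diagonal dimension | Conjugacy classes | Smooth | Classifiable by countable structures |
|---|---|---|---|
| $0$ | $1$ | yes | yes |
| $1$ | $2^{\aleph_0}$ | no | yes |
| each of $2,3,\dots,\infty$ | $2^{\aleph_0}$ | no | no |

Theorem A(2) also applies to $\mathcal O_k$ for $2\le k<\infty$, and to the reduced crossed product of any free action of a countably infinite group on the Cantor set. Part (1) fails for general Cartan subalgebras, as the Toeplitz algebra shows [KS].

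### Method

Inside a system of matrix units of the kind used by Glimm [Gl], we adjoin $d$ odometers to $A$. This gives a larger algebra $B$ in which $D$ is still a diagonal. Each odometer carries into the next level once positively and once negatively, an idea modelled on the cancellation of winding numbers in [Bl]. Berg's technique [Be] and an Elliott intertwining then show directly that $B\cong A$, without the classification of simple nuclear C\*-algebras. Varying the periods of the odometers proves (2a). Varying their phases proves (2b), through Hjorth's theory of turbulence [Hj].

## 2. A concrete model

Let $X$ be a second countable, locally compact, totally disconnected Hausdorff space. Let $D=C_0(X)$ act on $\ell^2(X)$ by multiplication. We identify compact open subsets of $X$ with projections in $D$. For an operator $b$ put $E(b)(y)=\langle b\delta_y,\delta_y\rangle$. This is a faithful conditional expectation onto $\ell^\infty(X)$.

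A *monomial* is an operator $v$ for which there is a homeomorphism $\alpha_v$ between compact open subsets of $X$ such that $v\delta_y\in\mathbb T\delta_{\alpha_v(y)}$ on the domain of $\alpha_v$, and $v\delta_y=0$ elsewhere. Products and adjoints of monomials are monomials. Every monomial satisfies $vD=Dv$ and $E(vbv^*)=vE(b)v^*$.

A *concrete pair* is a separable C\*-algebra $D\subset A\subset\mathcal B(\ell^2X)$ such that $E(A)\subset D$ and the set $\mathcal S(A)$ of monomials in $A$ has dense span. Note that every diagonal operator in $A$ then lies in $D$.

**Lemma 2.1.** *Let $(D\subset A)$ be a concrete pair.*

1. *For $v,w\in\mathcal S(A)$, the set where $\alpha_v=\alpha_w$ is compact open.*
2. *For $v\in\mathcal S(A)$ and $x\in X$, we have $qvq\in D$ for all small compact open $q\ni x$. For $a\in A$, we have $\|qaq-E(a)(x)q\|\to0$ as $q$ shrinks to $x$.*
3. *$D$ is a diagonal. Every normaliser maps each $\delta_y$ to a multiple of a basis vector, and $\mathcal S(A)$ is the set of normalising partial isometries.*
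4. *The inverse semigroup $\mathcal P(D\subset A)=\{\alpha_v:v\in\mathcal S(A)\}$ is countable.*

*Proof.* (1) The indicator function of this set is $|E(w^*v)|\in D$.

(2) If $\alpha_v$ fixes $x$, it fixes a neighbourhood of $x$ pointwise by (1), so $qvq$ is diagonal for small $q$. Otherwise $qvq=0$ for small $q$. The second claim follows by density.

(3) The commutant of $D$ is $\ell^\infty(X)$, so $D$ is maximal abelian in $A$. It contains an approximate unit because monomials have compact source and range. Unique extension of pure states follows from (2).

If $v$ is a normaliser and $q$ shrinks to $y$, the strong limit of $vqv^*$ is diagonal and has range $\mathbb Cv\delta_y$. Hence $v\delta_y$ is a multiple of a basis vector. If $v$ is also a partial isometry, it implements an isomorphism $v^*vD\to vv^*D$, so it is a monomial.

(4) If $\alpha_v\ne\alpha_w$, then $\|v-w\|\ge1$, and $A$ is separable. ∎

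Conversely, every ample diagonal in a separable algebra is isomorphic to a concrete pair. By [Ku, Re] it has the form $C_0(X)\subset C_r^*(G;\Sigma)$, where the *Weyl groupoid* $G$ is principal and étale and $\Sigma$ is the *Weyl twist*. Take one regular representation for each orbit and choose a unit vector in each fibre. The direct sum acts faithfully on $\ell^2(X)$, and unimodular sections over compact open bisections act as monomials. In this model $G\subset X\times X$ is the union of the graphs of the maps $\alpha_v$, and these graphs form a basis of compact open sets.

From now on all pairs are concrete.

## 3. Diagonal dimension and colourings

By definition [LLW], $\dim_{\rm diag}(D\subset A)\le d$ if the identity of $A$ is a point-norm limit of maps $\sum_{i=0}^d\varphi_i\psi_i$ of the following kind. Each $\psi_i:A\to\mathsf M_i$ is a completely positive contraction into a finite sum of matrix algebras, and it takes $D$ into the diagonal matrices. Each $\varphi_i:\mathsf M_i\to A$ is a completely positive contraction of order zero that takes matrix units to normalisers of $D$.

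A finite set $F=F^*\subset\mathcal S(A)$ defines a graph on $X$ of degree at most $|F|$, with edges $\{y,\alpha_v(y)\}$ for $v\in F$. The terms *$F$-distance* and *$F$-connected* refer to this graph. A *$(d+1)$-colouring* is a locally constant map $X\to\{0,\dots,d\}$. It is *$F$-bounded* if the monochromatic $F$-connected sets have bounded cardinality.

We use two elementary facts.

**(C1)** Suppose every $F$ has an $F$-bounded $(d+1)$-colouring. Then for every $F$ and $R$ there is a clopen partition $X=U_0\sqcup\dots\sqcup U_d$ such that the $F$-connected subsets of the $R$-neighbourhood of each $U_i$ have bounded size. To see this, take a colouring that is bounded for the set of products of at most $2R+1$ elements of $F$.

**(C2)** Suppose the $F$-connected subsets of a compact open set $V$ have bounded size. Then connectedness within $V$ is a compact open subgroupoid of $G$, since it is a finite union of graphs of monomials. Every compact open subgroupoid $H$ splits into finitely many *towers* (see [GPS, §3]). A tower consists of monomials $g_1,\dots,g_n\in\mathcal S(A)$ with a common source, called its base. The ranges of all these monomials partition the unit space of $H$, and the $H$-classes are the sets $\{\alpha_{g_j}(y)\}_j$ with $y$ in a base.

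The colouring condition is a form of the dynamic asymptotic dimension of [GWY], whose relation to diagonal dimension is studied in [LLW, §§5–6]. We prove the version we need, which allows twists.

**Proposition 3.1.** *For finite $d$, we have $\dim_{\rm diag}(D\subset A)\le d$ if and only if every $F$ has an $F$-bounded $(d+1)$-colouring.*

*Proof.* Given $F$, let $K$ be the union of the sources of its elements.

Suppose the colourings exist. Take $U_i$ as in (C1), and on $K$ put
$$h_i=\max\{0,1-\operatorname{dist}_F(\cdot,U_i)/R\},\qquad f_i=h_i\Big(\sum_jh_j^2\Big)^{-1/2}.$$
Extend $f_i$ by zero. Then $\sum f_i^2=K$, and $f_i$ varies by at most $\sqrt{d+1}/R$ along edges. So $\sum_if_ivf_i$ is close to $v$ for $v\in F$ when $R$ is large.

Split the support of $f_i$ into towers by (C2). Within one tower, the operators $g_j^*f_ivf_ig_l$ lie in $D$, and between different towers they vanish. Subdivide the bases so that these functions are nearly constant. For each tower choose a point $y$ in its base and set
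$$\psi_i(a)=\big(E(g_j^*f_iaf_ig_l)(y)\big)_{j,l},\qquad \varphi_i(e_{jl})=g_jg_l^*.$$
Take direct sums over the towers. These maps have the required form, and $\varphi_i\psi_i(v)$ is as close to $f_ivf_i$ as we wish. Since monomials have dense span, the dimension is at most $d$.

Conversely, choose $\varepsilon>0$ with $6\varepsilon(d+1)<1-\varepsilon$. Take maps $\Psi_i=\varphi_i\psi_i$ whose sum is within $\varepsilon$ of the identity on $K$, $v$ and $v^*v$ for all $v\in F$. The functions $h_i=E(\Psi_i(K))$ have sum at least $1-\varepsilon$ on $K$. So there is a colouring $c$ with $h_{c(y)}(y)>6\varepsilon$ for all $y\in K$.

Let $v\in F$ and $\eta=v\delta_y\neq0$. The matrix $\begin{pmatrix}v^*v&v^*\\ v&vv^*\end{pmatrix}$ is positive, so the numbers
$$\langle\Psi_i(v^*v)\delta_y,\delta_y\rangle+\langle\Psi_i(vv^*)\eta,\eta\rangle-2\operatorname{Re}\langle\Psi_i(v)\delta_y,\eta\rangle$$
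are nonnegative. Their sum over $i$ is at most $4\varepsilon$. Similarly, $\langle\Psi_i(K-v^*v)\delta_y,\delta_y\rangle\le2\varepsilon$. Hence for $i=c(y)$,
$$2\operatorname{Re}\langle\Psi_i(v)\delta_y,v\delta_y\rangle\ge h_i(y)-6\varepsilon>0.\tag{3.1}$$

By Lemma 2.1(3), the space $\mathbb C\delta_y+\varphi_i(\mathsf M_i)\delta_y$ is spanned by at most $1+\dim\mathsf M_i$ basis vectors. The operator $\varphi_i(1)$ is diagonal, being a sum of positive normalisers. Order zero maps satisfy $\varphi_i(a)\varphi_i(b)=\varphi_i(1)\varphi_i(ab)$ [WZ], so this space is invariant under $\varphi_i(\mathsf M_i)$. By (3.1), it contains $\delta_{y'}$ for every $y'$ joined to $y$ by a path of colour $i$. Thus $c$ is $F$-bounded. ∎

## 4. The type I case

Call $x\in X$ *recurrent* if it is not isolated in its $G$-orbit. The first assertion below is an instance of the classical Glimm–Effros criterion.

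**Lemma 4.1.** *$A$ is type I if and only if no point is recurrent. In that case $\dim_{\rm diag}(D\subset A)=0$.*

*Proof.* Recall that $A$ is type I if and only if the image of each irreducible representation contains the compact operators [Gl].

Suppose $A$ is type I. The representation on $\ell^2$ of the orbit of $x$ is irreducible, so some $a\in A$ acts there as the projection onto $\mathbb C\delta_x$. The continuous function $E(a)$ then isolates $x$ in its orbit.

Now suppose no point is recurrent, and let $\pi$ be irreducible. Write $D\cap\ker\pi=C_0(X\setminus Z)$, where $Z$ is closed, invariant and nonempty. If invariant open sets $U,V$ meet $Z$, then so does $U\cap V$. Otherwise $\pi(C_0(U)AC_0(V))=0$, contradicting irreducibility. By Baire's theorem, some $x\in Z$ has dense orbit in $Z$. This point is isolated in its orbit, hence in $Z$.

So $\pi(q)$ is the same nonzero projection for all small $q\ni x$. By Lemma 2.1(2), $\pi(q)\pi(A)\pi(q)=\mathbb C\pi(q)$. Hence $\pi(q)$ has rank one, and $A$ is type I.

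Finally, fix $F$. By Lemma 2.1(1), the set of points with finite $F$-component is open, and the size of the component is locally constant there. Its complement is compact and $F$-invariant. If nonempty, the complement contains a minimal closed $F$-invariant set, which is infinite. A non-isolated point of that set is recurrent, a contradiction. So all components are finite, and their sizes are bounded by compactness. Apply Proposition 3.1. ∎

*Proof of Theorem A(1).* By Lemma 4.1, every ample diagonal of $A$ has diagonal dimension zero. By [LLW, Theorem 4.1], this means that $A$ is AF and the diagonal is an AF diagonal. Any two AF diagonals are conjugate [Po, Theorem 5.7]. ∎

## 5. The construction

In Sections 5–8, $A$ is not type I, $x$ is a recurrent point, and $d$ is as in Theorem A(2).

### 5.1. Almost central extension

The next lemma is an elementary analogue of a device from [KOS].

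**Lemma 5.1.** *Let $F=F^*\subset\mathcal S(A)$ be finite and let $\varepsilon>0$. For every sufficiently small compact open $q\ni x$ there is a map $\Phi(h)=\sum_yc_yg_yhg_y^*$, a finite sum with $c_y\in\mathbb R$ and $g_y\in A$, such that*
$$q\Phi(h)=\Phi(h)q=h,\qquad \|[\Phi(h),v]\|\le\varepsilon\|h\|$$
*for all $h\in q\mathcal B(\ell^2X)q$ and $v\in F$.*

*Proof.* Fix an integer $R>2/\varepsilon$. For $y$ in the $F$-ball $\Lambda$ of radius $R$ about $x$, put $c_y=1-\operatorname{dist}_F(x,y)/R$. Choose $g_y\in\mathcal S(A)$ with $g_y\delta_x=\delta_y$, taking $g_x$ to be a projection. Replace each $g_y$ by $g_yq$.

For small $q$, the $g_y$ have source $q$ and orthogonal ranges, and $g_x=q$. This gives the first identity. Also $vg_y=0$ whenever $v\in F$ and $v\delta_y=0$.

Suppose $v\delta_y=\lambda_y\delta_{y'}$ with $|\lambda_y|=1$ and $y,y'\in\Lambda$. By Lemma 2.1(2), both $\|vg_y-\lambda_yg_{y'}\|$ and $\|g_{y'}^*v-\lambda_yg_y^*\|$ tend to zero as $q$ shrinks. If $c_y\ne0$, all neighbours of $y$ lie in $\Lambda$. Hence for small $q$ the commutator $v\Phi(h)-\Phi(h)v$ is within $\varepsilon\|h\|/2$ of
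$$\sum_{y,y'\in\Lambda,\ y'=\alpha_v(y)}\lambda_y(c_y-c_{y'})\,g_{y'}hg_y^*.$$
The summands have orthogonal sources and orthogonal ranges, so the sum has norm at most $\|h\|/R$. ∎

### 5.2. Parameters and matrix units

Put $d_n=d$ if $d<\infty$, and $d_n=n+1$ if $d=\infty$. Our parameter is
$$s=(\xi,r)\in\{0,1\}^{\mathbb N}\times[0,1]^{\mathbb N},\qquad\mathbb N=\{1,2,\dots\}.$$
Set
$$m_n=2^{3^n+\xi_n},\qquad N_n=m_1\cdots m_n,\qquad I_n=\big(\{0,\dots,m_n-1\}\times\{\pm1\}\big)^{d_n},$$
with $N_0=1$. Then $N_{n-1}/m_n\le2^{-n}$. Let $J_n\supset I_n$ be the alphabet obtained for $\xi_n=1$. Alphabets of different levels are regarded as disjoint.

Fix a compatible metric on $X$, a dense sequence $(v_n)$ in $\mathcal S(A)$, and a compact open $q_0\ni x$. Put $F_0=\emptyset$. For $n\ge1$ make the following choices in order. None of them depends on $s$.

**(T1)** Choose a compact open $p_n$ with $x\in p_n\subset q_{n-1}$, and monomials $t_a\in\mathcal S(A)$ for $a\in J_n$. They should have source $p_n$ and pairwise disjoint ranges in $q_{n-1}\setminus p_n$. This is possible because $q_{n-1}$ contains infinitely many points of the orbit of $x$.

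**(T2)** Let $F_n$ consist of all products of one to five elements of $F_{n-1}\cup\{v_n,v_n^*\}\cup\{t_a,t_a^*:a\in J_n\}$.

**(T3)** If $d<\infty$, use Proposition 3.1 to choose a $(d+1)$-colouring $c_n$ whose monochromatic $F_n$-connected sets have at most $\mu_n<\infty$ points. If $d=\infty$, put $\mu_n=0$.

**(T4)** Choose a compact open $q_n$ with $x\in q_n\subset p_n$, so small that:

- distinct points of $q_n$ have $F_n$-distance greater than $\mu_n+5$, as Lemma 2.1(2) allows;
- the image of $q_n$ under $\alpha_v$ has diameter at most $1/n$ for each $v\in F_n$;
- Lemma 5.1 gives a map $\Phi_n$ for $q_n$, $F_n$ and $\varepsilon_n=2^{-n}/|F_n|$.

Consider the directed graph with edges $y\to\alpha_{t_a}(y)$, over all levels. The ranges of all the $t_a$ are disjoint, so every vertex has at most one incoming edge. The number of sets $p_n$ containing a point strictly decreases along each edge, so there are no directed cycles. The graph is therefore a forest. After multiplying basis vectors by unimodular scalars, we may assume
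$$t_a\delta_y=\delta_{\alpha_{t_a}(y)}\qquad(a\in J_n,\ y\in p_n).$$
We abbreviate $\alpha_{t_a}(y)$ to $t_ay$.

Let $I_{[n,k]}=I_n\times\dots\times I_k$. For a word $u=a_n\cdots a_k$, put $t_u=t_{a_n}\cdots t_{a_k}\in F_k$. Define
$$P_n=\sum_{a\in I_n}t_at_a^*\le q_{n-1},\qquad O_n=p_n-P_{n+1}.$$
Note that $x\in O_n$. Each point of $P_n$ has exactly one of the following descriptions.

- It is $t_uy$ for unique $k\ge n$, $u\in I_{[n,k]}$ and $y\in O_k$. We say it has *depth* $k$.
- It is the unique point $y_\omega$ of $\bigcap_kt_{a_n\cdots a_k}P_{k+1}$, for an infinite word $\omega=a_na_{n+1}\cdots$. We say it has *infinite depth*.

The sets in this intersection are nested, compact open, and of diameter at most $1/k$.

### 5.3. Signed odometers

Let $\Gamma_n=\mathbb Z^{d_n}\subset\Gamma_{n+1}$, with the supremum norm and standard basis $(e_i)$. For $g\in\Gamma_n$ and $a=(j_i,\sigma_i)_i\in I_n$, define an action and a *carry* by
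$$ga=(j_i+g_i\bmod m_n,\ \sigma_i)_i,\qquad \kappa(g,a)=\big(\sigma_i\lfloor(j_i+g_i)/m_n\rfloor\big)_i .$$
Extend these to words by $g(au)=(ga)(\kappa(g,a)u)$ and $\kappa(g,au)=\kappa(\kappa(g,a),u)$, with $\kappa(g,\emptyset)=g$. This is an action of $\Gamma_n$ in which different coordinates do not interact, and
$$\kappa(g+h,u)=\kappa(g,hu)+\kappa(h,u),\qquad\|\kappa(g,u)\|\le\|g\|.\tag{5.1}$$
An element $g$ fixes $u\in I_{[n,k]}$ exactly when $m_n\cdots m_k$ divides every $g_i$. In that case $\kappa(g,u)_i=\pm g_i/(m_n\cdots m_k)$, where the sign is the product of the $i$-th signs in $u$.

Define an action $T_n$ of $\Gamma_n$ on $P_n$ by
$$T_n^g(t_uy)=t_{gu}y\quad(u\in I_{[n,k]},\ y\in O_k),\qquad T_n^g(y_\omega)=y_{g\omega}.$$
The map $T_n^g$ is clearly continuous at points of finite depth. It is continuous at the other points because it maps $t_uP_{k+1}$ onto $t_{gu}P_{k+1}$. The action is free on the points of infinite depth.

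We now add phases. For $a=(j_i,\sigma_i)_i\in I_k$ put
$$\beta_k(a)=r_kN_{k-1}\sin^2(\pi j_2/m_k)$$
if $d\ge2$, and put $\beta_k=0$ if $d=1$. Then $|\beta_k(ha)-\beta_k(a)|\le\pi2^{-k}\|h\|$.

Let $\chi_n^g:P_n\to\mathbb R$ vanish at infinite depth and satisfy
$$\chi_n^g=\kappa(g,u)_1\,\beta_k(a)\quad\text{on }t_{ua}O_k\qquad(u\in I_{[n,k-1]},\ a\in I_k).$$
This function need not be continuous. Define a monomial with source and range $P_n$ by
$$V_n^g\delta_y=e^{\mathrm i\chi_n^g(y)}\,\delta_{T_n^gy},$$
and let
$$B=B_s=C^*\big(A,\ V_n^g:n\ge1,\ g\in\Gamma_n\big).$$

The definitions give the recursion
$$V_n^g=\sum_{a\in I_n}t_{ga}\Big(e^{\mathrm ig_1\beta_n(a)}O_n+V_{n+1}^{\kappa(g,a)}\Big)t_a^*.\tag{5.2}$$
They also give
$$V_n^gV_n^h=V_n^{g+h}e^{\mathrm i\theta_n^{g,h}},\qquad\theta_n^{g,h}=\chi_n^g\circ T_n^h+\chi_n^h-\chi_n^{g+h}.\tag{5.3}$$
By (5.1), the value of $\theta_n^{g,h}$ on $t_{ua}O_k$ is
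$$\kappa(g,hu)_1\big(\beta_k(\kappa(h,u)a)-\beta_k(a)\big),$$
which has modulus at most $\pi2^{-k}\|g\|\|h\|$. Hence $\theta_n^{g,h}$ is continuous, and
$$\theta_n^{g,h}\in D,\qquad\|\theta_n^{g,h}\|\le\pi2^{-n}\|g\|\|h\|.\tag{5.4}$$
It vanishes if $d=1$, if $g_1=0$, or if $h_2=0$. In particular $V_n^{-e_i}=(V_n^{e_i})^*$.

### 5.4. The enlarged pair is a diagonal

For integers $k,\rho\ge1$ put
$$L_{k,\rho}=\operatorname{span}\{vf,\ vV_{k+1}^gv'f:\ v,v'\in F_k,\ \|g\|\le\rho,\ f\in D\}.$$

**Proposition 5.2.** *The spaces $L_{k,\rho}$ increase in both indices, and their union is dense in $B$. The pair $(D\subset B)$ is concrete, so $D$ is a diagonal in $B$.*

*Proof.* Each $L_{k,\rho}$ is a self-adjoint $D$-bimodule, by (5.3) and (5.4). By (5.2) and (T2), the sets $L_{k,\rho}$, $F_kL_{k,\rho}$ and $L_{k,\rho}F_k$ lie in $L_{k+1,\rho}$.

Write $P=P_{k+1}\le q_k$. By the separation condition in (T4),
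$$Pv'wP\in D\qquad(v',w\in F_k).\tag{5.5}$$
Hence
$$(vV_{k+1}^gv')(wV_{k+1}^hw')\in vV_{k+1}^{g+h}w'D.$$
So $L_{k,\rho}L_{k,\rho}\subset L_{k+1,2\rho}$, and the union is a \*-algebra. It contains every $v_n$, and every $V_n^g$ by (5.2), so it is dense.

It remains to show $E(L_{k,\rho})\subset D$. We may increase $k$ until $m_{k+1}>\rho$. Let $V=V_{k+1}^g$ with $\|g\|\le\rho$. Then $E(V)=P$ if $g=0$. Otherwise $E(V)=0$, because $g$ moves every letter of $I_{k+1}$. By (5.5),
$$E(vVv')=vE(Vv'v)v^*=vE(V)(Pv'vP)v^*\in D.\qquad∎$$

**Lemma 5.3.**

1. *If $\xi$ and $\xi'$ agree eventually, then $B_{(\xi,0)}=B_{(\xi',0)}$.*
2. *If $N_{k-1}(r_k-r'_k)\to0$, then $B_{(\xi,r)}=B_{(\xi,r')}$.*
3. *The Weyl groupoid of $(D\subset B_{(\xi,r)})$ does not depend on $r$.*

*Proof.* (1) By (5.2), for every $n$ the algebra $B$ is generated by $A$ and the $V_k^g$ with $k\ge n$. For $r=0$ these depend only on $\xi_n,\xi_{n+1},\dots$.

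(2) At depth $k$, the two functions $\chi_n^g$ differ by at most $\|g\|N_{k-1}|r_k-r_k'|$. Their difference is therefore continuous, so the two versions of $V_n^g$ differ by a unitary of $P_nD$.

(3) The groupoid is covered by the compact open graphs of compositions of the maps $T_n^g$ and $\alpha_v$, $v\in\mathcal S(A)$. These maps do not depend on $r$. ∎

## 6. The dimension of the new pair

**Proposition 6.1.** $\dim_{\rm diag}(D\subset B)=d$.

*Proof. Lower bound.* Let $1\le\ell\le d$ be finite and choose $n$ with $d_n\ge\ell$. Let $F$ consist of the $V_n^g$ with $g\in\mathbb Z^\ell$ and $\|g\|\le1$, together with their adjoints. The $F$-component of a point of infinite depth is a copy of $\mathbb Z^\ell$ with supremum-norm adjacency. By the $\ell$-dimensional Hex theorem [Ga], every colouring of this graph with $\ell$ colours has arbitrarily large monochromatic connected sets. Proposition 3.1 shows that the dimension is at least $\ell$.

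*Upper bound.* Let $d<\infty$ and let $F=F^*\subset\mathcal S(B)$ be finite. Choose $\rho$ and $k$ such that each element of $F$ has distance less than $1$ from $L_{k,\rho}$, and such that $m:=m_{k+1}\ge(d+1)\rho$. Write $P=P_{k+1}$ and $T=T_{k+1}$. All distances between points below are $F_k$-distances.

If $y,y'$ are $F$-adjacent, some spanning element of $L_{k,\rho}$ has a nonzero $(y',y)$ entry. So one of the following holds:

- (i) $\operatorname{dist}(y,y')\le1$;
- (ii) $\operatorname{dist}(y,z)\le1$ and $\operatorname{dist}(y',T^gz)\le1$ for some $z\in P$ and $\|g\|\le\rho$.

First colour $P$. For $z$ in the range of $t_a$, where $a=(j_i,\sigma_i)_i\in I_{k+1}$, let $c'(z)$ be the least $l\in\{0,\dots,d\}$ such that none of $j_1,\dots,j_d$ lies in $[l\rho,(l+1)\rho)$. Consider a chain of points of colour $l$ with steps $T^g$, $\|g\|\le\rho$. Along it, no coordinate can cross an interval of $[l\rho,(l+1)\rho)+m\mathbb Z$. So such chains reach at most $(2m)^d$ points from any starting point.

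Now colour $X$ by
$$c(y)=\begin{cases}c'(z)&\text{if }\operatorname{dist}(y,z)\le1\text{ for some }z\in P,\\ c'(z)+1\bmod(d+1)&\text{if }\operatorname{dist}(y,z)=2\text{ for some }z\in P,\\ c_k(y)&\text{otherwise.}\end{cases}$$
By (T4) the point $z$ is unique, and $c$ is locally constant. Let $C$ be a monochromatic $F$-connected set.

Suppose some $y\in C$ is within distance $1$ of a point $z\in P$. Since $d\ge1$, the sphere of radius $2$ about $z$ has a different colour. So a step of type (i) within $C$ stays in the unit ball about $z$. A step of type (ii) leads to the unit ball about a point $T^gz$ with $c'(T^gz)=c'(z)$. Hence $|C|\le(2m)^d(1+|F_k|)$.

Otherwise all edges in $C$ are of type (i). We claim that $C$ meets at most one of the spheres of radius $2$ about points of $P$. If not, take a shortest path in $C$ joining two different such spheres. Its interior is $c_k$-monochromatic and connected, so it has at most $\mu_k$ points. The two centres are then at distance at most $\mu_k+5$, contradicting (T4).

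After removing the at most $|F_k|^2$ points of that one sphere, $C$ splits into components of size at most $\mu_k$. So $|C|\le|F_k|^2(1+|F_k|\mu_k)$. Thus $c$ is $F$-bounded, and Proposition 3.1 applies. ∎

## 7. The new algebra is isomorphic to the old one

The opposite signs in the carry are used in the next lemma.

**Lemma 7.1.** *For each $n$ there are self-adjoint $h_1,\dots,h_{2d_n}\in P_nBP_n$ of norm at most $\pi/2$ such that $w=e^{\mathrm ih_1}\cdots e^{\mathrm ih_{2d_n}}$ satisfies*
$$\operatorname{dist}(w^*V_n^{e_i}w,\ P_nAP_n)\le\eta_n:=\pi/m_n+4\pi d_n2^{-n}\qquad(i\le d_n).$$

*Proof.* Put $m=m_n$ and $Q=\sum_{a\in I_n}t_aP_{n+1}t_a^*$. By (5.2), $V_n^{e_i}$ commutes with $Q$, and $V_n^{e_i}(1-Q)\in A$. It therefore suffices to work in $QBQ$.

The matrix units $t_aP_{n+1}t_{a'}^*\in A$ give an identification
$$QBQ=(M_m\otimes M_2)^{\otimes d_n}\otimes P_{n+1}BP_{n+1},$$
under which scalar matrices lie in $A$. Let $z_i=V_{n+1}^{e_i}$. With matrices placed in the $i$-th tensor factor, (5.2) reads
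$$U_i:=V_n^{e_i}Q=\sum_{j=0}^{m-2}e_{j+1,j}\otimes1+e_{0,m-1}\otimes\operatorname{diag}(z_i,z_i^*).$$
Let $S_i\in A$ be the cyclic shift obtained by replacing $z_i$ with $1$.

Let $R(t)\in M_2$ be rotation through the angle $\pi t/2$. Put
$$Z_i=\operatorname{diag}(z_i,1),\qquad H_i(t)=Z_iR(t)Z_i^*R(t)^*.$$
Then $H_i$ is a $\pi$-Lipschitz path of unitaries from $H_i(0)=1$ to $H_i(1)=\operatorname{diag}(z_i,z_i^*)$. Define
$$w_i=\sum_{j=0}^{m-1}e_{jj}\otimes H_i(1-j/m).$$
We have $w_i=(Z_i\widetilde RZ_i^*)\widetilde R^*$, where $\widetilde R=\sum_je_{jj}\otimes R(1-j/m)$. So $w_i$ is a product of two exponentials $e^{\mathrm ih}$ with $h=h^*$ and $\|h\|\le\pi/2$.

The nonzero entries of $w_i^*U_iw_i$ are $H_i(1-\frac{j+1}m)^*H_i(1-\frac jm)$ in position $(j+1,j)$, and $H_i(1/m)$ in position $(0,m-1)$. Hence
$$\|w_i^*U_iw_i-S_i\|\le\pi/m.$$

By (5.3) and (5.4), $\|[z_i,z_l]\|\le\pi2^{-n}$. Each of $U_i$ and $w_i$ is a product of scalar unitaries in the $i$-th factor and two unitaries of the form $(1-e)+e\otimes z_i^{\pm1}$, with $e$ a scalar projection in that factor. So for $l\ne i$,
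$$\|[w_l,U_i]\|\le4\pi2^{-n},\qquad[w_l,S_i]=0.$$
Conjugating $U_i$ successively by $w_1,\dots,w_{d_n}$ therefore gives an element within $\eta_n$ of $S_i$. Take $w=w_1\cdots w_{d_n}+(1-Q)$. ∎

**Lemma 7.2.** *There are unitaries $W_n\in B+\mathbb C1$ such that $\|[W_n,a]\|\to0$ for all $a\in A$, and $\operatorname{dist}(W_n^*bW_n,A)\to0$ for all $b\in B$.*

*Proof.* For $n\ge2$ take $h_j$ and $w$ from Lemma 7.1, and put
$$W_n=e^{\mathrm i\Phi_{n-1}(h_1)}\cdots e^{\mathrm i\Phi_{n-1}(h_{2d_n})}.$$
By Lemma 5.1, $W_n$ commutes with $q_{n-1}$ and agrees with $w$ on its range. In particular $W_n$ commutes with $P_n$, and $W_n^*bW_n=w^*bw$ for $b\in P_nBP_n$. Moreover
$$\|[W_n,v]\|\le\pi d_n2^{1-n}/|F_{n-1}|\qquad(v\in F_{n-1}).\tag{7.1}$$
This proves the first claim.

The elements $b$ satisfying the second claim form a C\*-algebra containing $A$. By (5.3), it suffices to treat $b=V_k^{e_i}$. For $n>k$, iterating (5.2) gives
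$$V_k^{e_i}=\sum_{l=k}^{n-1}\sum_{u\in I_{[k,l]}}\lambda_u\,t_{e_iu}O_lt_u^*+\sum_{u\in I_{[k,n-1]}}t_{e_iu}V_n^{\kappa(e_i,u)}t_u^*,\tag{7.2}$$
where $|\lambda_u|=1$ and $\kappa(e_i,u)\in\{0,\pm e_i\}$.

Substitute $O_l=p_l-\sum_{a\in I_{l+1}}t_at_a^*$ for $l<n-1$, and $O_{n-1}=p_{n-1}-P_n$. The $t_u$ are distinct elements of $F_{n-1}$. So (7.2) becomes a sum of at most $4|F_{n-1}|$ terms $\lambda vb'v'$, with $|\lambda|=1$, $v,v'\in F_{n-1}$ and $b'\in\{1,P_n,V_n^{\pm e_i}\}$.

By (7.1), $W_n^*V_k^{e_i}W_n$ is therefore within $8\pi d_n2^{1-n}$ of the right side of (7.2) with each $V_n^\kappa$ replaced by $w^*V_n^\kappa w$. The first sum there lies in $A$. In the second, each $w^*V_n^\kappa w$ is within $\eta_n$ of $P_nAP_n$, and the summands have orthogonal sources and orthogonal ranges. Thus
$$\operatorname{dist}(W_n^*V_k^{e_i}W_n,A)\le8\pi d_n2^{1-n}+\eta_n\longrightarrow0.\qquad∎$$

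**Proposition 7.3.** *There are isomorphisms $\Theta_s:A\to B_s$ such that $s\mapsto D_s:=\Theta_s^{-1}(D)$ is Borel.*

*Proof.* We run the one-sided intertwining argument of [Rø, Proposition 2.3.5] with explicit choices. Let $(a_j)$ be dense in $A$. Fix an enumeration of the \*-polynomials over $\mathbb Q+\mathrm i\mathbb Q$, without constant term, in the $v_n$ and $V_n^g$. This gives a dense sequence $(b_j)$ in $B_s$.

Start with $Y_0=1$ and $\mathcal A_0=\emptyset$. At step $l$, use Lemma 7.2 to choose the least $n$ for which $Y_l=Y_{l-1}W_n$ satisfies
$$\|[W_n,a]\|<2^{-l}\quad(a\in\mathcal A_{l-1}),\qquad\operatorname{dist}(Y_l^*b_jY_l,A)<2^{-l}\quad(j\le l).$$
For each $j\le l$, take the first $a_i$ at distance less than $2^{-l}$ from $Y_l^*b_jY_l$. Form $\mathcal A_l$ by adding these elements and $a_l$ to $\mathcal A_{l-1}$.

Then $\Theta_s(a)=\lim_lY_laY_l^*$ exists for every $a\in A$ and defines an isometric \*-homomorphism into $B_s$. We have $\operatorname{dist}(b_j,\Theta_s(A))\le2^{1-l}$ for all $l\ge j$, so $\Theta_s$ is surjective.

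For measurability, we first pass to a separable Hilbert space. The closed sets
$$X_n=\bigcap_{k\ge n}\ \bigcup_{u\in J_n\times\dots\times J_k}t_up_k$$
are nowhere dense. Indeed, each point of $X_n$ is a limit of points $t_ux$, and these lie outside $X_n$. By Lemma 2.1(4), the $G$-saturation of $\bigcup_nX_n$ is meagre. So there is a countable dense $G$-invariant set $X'$ that misses every $X_n$.

For $y\in X'$, the vectors $V_n^g\delta_y$ and $(V_n^g)^*\delta_y$ lie in $\ell^2(X')$ and depend continuously on finitely many coordinates of $s$. Restriction to $\ell^2(X')$ is faithful on each $B_s$, because $E(b^*b)$ is continuous and $E$ is faithful.

On $\ell^2(X')$, the operators $V_n^g$ and $b_j$ are thus bounded, \*-strongly continuous functions of $s$. So are the $W_n$, by their explicit formulas. The norm of any \*-polynomial in these operators and elements of $A$ is therefore lower semicontinuous in $s$. Hence all the choices above are Borel, and so is
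$$\operatorname{dist}(a,D_s)=\lim_l\ \inf_{f\in D}\|Y_laY_l^*-f\|,$$
where the infimum may be taken over a countable dense set. ∎

By Propositions 5.2 and 6.1, each $D_s$ is a diagonal of $A$ with spectrum $X$ and diagonal dimension $d$. Two of them are conjugate exactly when the corresponding pairs $(D\subset B_s)$ are isomorphic.

## 8. Non-conjugacy

An isomorphism of pairs preserves monomials by Lemma 2.1(3). It therefore induces a homeomorphism of spectra that conjugates the countable semigroups $\mathcal P$. Both arguments below rest on this countability.

*Proof of Theorem A(2a).* Under $T_1^{e_1}$, points of depth $k$ have least period $N_k$, and points of infinite depth are not periodic. Every finite depth occurs. So the set of least periods is $\{N_k:k\ge1\}$, which determines $\xi$.

The elements of one countable semigroup $\mathcal P$ realise only countably many sets of periods. Hence each conjugacy class contains $D_{(\xi,0)}$ for only countably many $\xi$. This gives continuum many classes. There cannot be more, since $A$ is separable.

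By Lemma 5.3(1), a Borel real-valued conjugacy invariant gives a Borel function of $\xi$ that is unchanged by altering finitely many coordinates. By Kolmogorov's zero–one law, it is constant on a set of full Bernoulli measure. That set is uncountable, so the invariant is not complete. ∎

For the rest of this section let $d\ge2$ and $\xi=0$. The integers $N_k$ are then fixed.

**Lemma 8.1.** *The sequences $r$ for which $D_{(0,r)}$ lies in a given conjugacy class belong to countably many cosets of $c_0$.*

*Proof.* We attach to each concrete pair a countable set of cosets of $c_0$, invariantly under isomorphism. We then show that the set attached to $(D\subset B_{(0,r)})$ contains $r+c_0$.

*The invariant.* Consider triples $(u_1,u_2,\theta)$ with the following properties.

- The $u_i$ are monomials of the pair whose sources and ranges all equal one compact open set $P$.
- The function $\theta\in C(P,\mathbb R)$ satisfies $u_1u_2=u_2u_1e^{\mathrm i\theta}$. In particular, the maps $\alpha_i=\alpha_{u_i}$ commute.
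- We have $\alpha_2^{N_k/2}\to\mathrm{id}_P$ uniformly.

Define seminorms on $C(P,\mathbb R)$ by
$$\nu_k(f)=\frac1{N_k}\sup_y\Big|\sum_{l=0}^{N_k-1}\ \sum_{j=0}^{N_k/2-1}f(\alpha_1^l\alpha_2^jy)\Big|.$$
Here $y$ ranges over the points of least $\alpha_1$-period $N_k$, and $\sup\emptyset=0$. Attach to the triple the coset $(\nu_k(\theta))_k+c_0$.

*Countability.* There are countably many possibilities for $(\alpha_1,\alpha_2)$. Fix one, and one triple realising it. Since $P$ is totally disconnected, any other such triple has $u_i'=u_ie^{\mathrm if_i}$ with $f_i\in C(P,\mathbb R)$. Then
$$\theta'=\theta+2\pi f_0+(f_1\circ\alpha_2-f_1)+(f_2-f_2\circ\alpha_1)$$
for some $f_0$ in the countable group $C(P,\mathbb Z)$. Telescoping gives
$$\nu_k(f_2-f_2\circ\alpha_1)=0,\qquad\nu_k(f_1\circ\alpha_2-f_1)\le\|f_1\circ\alpha_2^{N_k/2}-f_1\|\to0.$$
So the coset attached to the new triple depends only on $f_0$. This proves countability.

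*Computation.* In $B_{(0,r)}$ take $u_i=V_1^{e_i}$. The map $\alpha_2^{N_k/2}$ fixes all points of depth less than $k$. It also preserves each set $t_uP_k$ with $u\in I_{[1,k-1]}$, so it tends to the identity uniformly. By (5.3) and (5.4), we may take
$$\theta=\theta_1^{e_1,e_2}=\chi\circ\alpha_2-\chi,\qquad\chi=\chi_1^{e_1}.$$

The points of least $\alpha_1$-period $N_k$ are those of the sets $t_{ua}O_k$, with $u\in I_{[1,k-1]}$ and $a=(j_i,\sigma_i)_i\in I_k$. For such a point $y$, the map $\alpha_1$ leaves $j_2$ unchanged. So (5.1) gives
$$\sum_{l=0}^{N_k-1}\chi(\alpha_1^ly)=\kappa(N_ke_1,u)_1\,\beta_k(a)=\pm N_kr_k\sin^2(\pi j_2/m_k),$$
with a sign depending only on $u$. The map $\alpha_2^{N_k/2}$ fixes $u$ and adds $m_k/2$ to $j_2$ modulo $m_k$. The double sum defining $\nu_k(\theta)$ therefore telescopes to $\pm N_kr_k\cos(2\pi j_2/m_k)$. Hence $\nu_k(\theta)=r_k$. ∎

*Proof of Theorem A(2b).* The translation action of $c_0$ on $\mathbb R^{\mathbb N}$ is turbulent. Hjorth's theorem [Hj, Chapter 3] therefore gives the following statement. If a Borel map from $\mathbb R^{\mathbb N}$ to countable structures sends each coset of $c_0$ into one isomorphism class, then it sends a comeagre set into one isomorphism class.

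For $\zeta\in\mathbb R^{\mathbb N}$ put $r_k(\zeta)=\sin^2(\zeta_k/N_{k-1})$. Then
$$N_{k-1}|r_k(\zeta)-r_k(\zeta')|\le|\zeta_k-\zeta_k'|.$$
By Lemma 5.3(2), the Borel map $\zeta\mapsto D_{(0,r(\zeta))}$ sends each coset of $c_0$ into one conjugacy class. If conjugacy were classifiable by countable structures, some conjugacy class would have comeagre preimage.

By Lemma 8.1, this preimage lies in a countable union of sets of the form
$$\{\zeta:\ |r_k(\zeta)-r_k^0|\le\tfrac14\text{ for all }k\ge n\},$$
with $r^0$ and $n$ fixed. Each such set is closed and nowhere dense, because every $r_k$ takes all values in $[0,1]$. This is a contradiction. The statement about Weyl groupoids is Lemma 5.3(3). ∎

At most one conjugacy class in this family has trivial twist. In particular, the CAR algebra has continuum many non-conjugate Cantor spectrum diagonals with nontrivial twist.

## 9. Dimension one: proof of Theorem B

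Let $(D\subset A)$ be a concrete pair of diagonal dimension at most one, with Weyl twist $\Sigma\to G$.

### The twist is trivial

For continuous $f:X\to\mathbb T$ write $\partial f(y',y)=f(y')\overline{f(y)}$. The towers in (C2) give two facts about a compact open subgroupoid $H$.

- The twist has a continuous multiplicative section over $H$, and any two such sections differ by some $\partial f$.
- Every continuous $H$-invariant $\mathbb T$-valued function on the unit space of $H$ equals $e^{\mathrm i\phi}$, with $\phi$ continuous, $H$-invariant and $|\phi|\le2\pi$.

We inductively choose increasing finite sets $F_n=F_n^*\subset\mathcal S(A)$, unrelated to those of Section 5. Let $Z_n$ be the union of their sources, and assume the projection $Z_n$ lies in $F_n$. Let $K_n\subset G$ be the union of their graphs.

Apply (C1) to $F_n$ with $R=2^n$ to get a partition $X=U_0\sqcup U_1$. Let $H_n^i$ be the compact open subgroupoid with unit space $Z_n$ generated by the $F_n$-edges inside the $R$-neighbourhood of $U_i$. Put
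$$h_n=\min\{1,\ 2^{-n}\operatorname{dist}_{F_n}(\cdot,U_0)\}.$$
All edges at $y$ lie in $H_n^0$ if $h_n(y)<1$, and they all lie in $H_n^1$ if $h_n(y)>0$. Choose the sets $F_{n+1}$ so that $K_{n+1}\supset H_n^0\cup H_n^1$ and $\bigcup_nK_n=G$.

Call a continuous section of $\Sigma$ over $H_n^0\cup H_n^1$ *$n$-admissible* if it is multiplicative on each $H_n^i$. Such sections exist: choose one on each $H_n^i$, and correct the second by a coboundary so that they agree on the intersection. An $n$-admissible section is multiplicative on composable pairs from $K_n$, since two edges at a common point lie in a common $H_n^i$. In particular, an $(n+1)$-admissible section restricts to an $n$-admissible one.

Let $\tau_n$ be $n$-admissible and let $\tau$ be $(n+1)$-admissible. Write $\tau=\partial f_i\cdot\tau_n$ on $H_n^i$. Then $f_1/f_0$ is invariant under $H_n^0\cap H_n^1$. So on $Z_n$ it equals $e^{\mathrm i\phi}$, with $\phi$ continuous, invariant under this intersection, and $|\phi|\le2\pi$. Put $f=f_0e^{\mathrm ih_n\phi}$ on $Z_n$ and $f=1$ elsewhere. Define the $(n+1)$-admissible section
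$$\tau_{n+1}=\overline{\partial f}\cdot\tau .$$

Let $\gamma\in K_n$. If $h_n$ is $0$ at both ends of $\gamma$, or $1$ at both ends, then $\tau_{n+1}(\gamma)=\tau_n(\gamma)$. Otherwise $\gamma\in H_n^0\cap H_n^1$, so $\phi$ has the same value at both ends, and
$$|\tau_{n+1}(\gamma)/\tau_n(\gamma)-1|\le2\pi2^{-n}.$$
The sections $\tau_n$ therefore converge uniformly on compact sets to a continuous multiplicative section over $G$. Thus $\Sigma$ is trivial.

### Classification

The pair is now isomorphic to $(C_0(X)\subset C_r^*(G))$. Stone duality recovers $X$ from the idempotents of $\mathcal P(D\subset A)$, and $G$ is the groupoid of germs of this semigroup. So the isomorphism class of the countable semigroup $\mathcal P(D\subset A)$ is a complete invariant. It remains to check that, for fixed $A$, the semigroup depends on $D$ in a Borel way.

The Kuratowski–Ryll-Nardzewski theorem [Ke, Theorem 12.13] gives a dense sequence in $D$ that is Borel in $D$. Functional calculus then gives a Borel enumeration of the projections of $D$.

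Fix a countable dense subset of the unit ball of $A$. For $a$ in this set and projections $e,e'\in D$, call $(a,e,e')$ *good* if there is a bijection $p\mapsto p'$ from the projections of $eD$ to those of $e'D$ with
$$\|apa^*-p'\|<\tfrac1{10},\qquad\|a^*p'a-p\|<\tfrac1{10}.$$
Such a bijection is unique and preserves order in both directions. So it comes from a homeomorphism $\alpha:e\to e'$.

Every $\alpha_v$ arises in this way, by taking $\|a-v\|<1/20$. Conversely, suppose $\alpha$ comes from a good triple. Letting $p$ shrink to $y\in e$ gives
$$|\langle a\delta_y,\delta_{\alpha(y)}\rangle|^2\ge\tfrac9{10}.$$
So some $v\in\mathcal S(A)$ has $\alpha_v(y)=\alpha(y)$. By continuity, $|E(v^*a)|^2>1/2$ near $y$. Since $\|a\|\le1$, this forces $\alpha_v=\alpha$ near $y$. Patching over a finite clopen partition of $e$ gives $\alpha\in\mathcal P(D\subset A)$.

Goodness, equality of the resulting maps, and their composition are all expressed by norm inequalities with countably many quantifiers. Keeping the first good triple for each map thus gives a Borel presentation of $\mathcal P(D\subset A)$. This proves Theorem B. ∎

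*Proof of Corollary C.* The AF diagonals are exactly the diagonals of dimension zero, and they form one conjugacy class. A unital simple infinite-dimensional AF algebra is not type I, and its AF diagonal has Cantor spectrum. Apply Theorems A and B. ∎
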